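# Brakke's regularity theorem for anisotropic mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an ε-regularity theorem for Brakke flows of anisotropic surface energies, in every dimension and codimension and for every smooth mobility. The energy is assumed to satisfy the quadratic exposed condition, which for hypersurfaces covers all smooth uniformly convex norms. It follows that unit-density flows are smooth almost everywhere at almost every time, and that every integral flow is smooth on a dense open subset of its support. We also extend Brakke's perpendicularity theorem to all integral varifolds with locally bounded anisotropic first variation. No monotonicity formula is used.

## 1. Introduction

### 1.1 Setting

Fix $1\le m<n$ and $k=n-m$. Let $G$ be the Grassmannian of $m$-planes in $\mathbb R^n$, identified with orthogonal projections. Let $F:G\to(0,\infty)$ be smooth.

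An integral varifold $V=\mathbf v(M,\theta)$ in an open set $U$, with tangent planes $S=S(z)$, has *energy measure* $\mu=F(S)\,\theta\,\mathcal H^m\llcorner M$. For $T\in G$ we put $\mu_T=F(T)\mathcal H^m\llcorner T$. The first variation of the energy is
$$\delta_FV(X)=\int \operatorname{tr}\big(DX\,\Pi(S)\big)\,d\mu .$$
Here $\Pi(S)$ is a projection onto $S$, in general oblique, that depends smoothly on $S$. In the notation of [DDG], $\Pi=B_F^t/F$. When $\delta_FV$ is locally bounded, we write
$$\delta_FV(X)=-\int X\cdot d\mathbf H,\qquad \mathbf H=H\mu+\mathbf H^s,\qquad \mathbf H^s\perp\mu .$$

Throughout, $F$ satisfies the *quadratic exposed condition* of Jakimiuk, Kolasiński and Leśniak (see [DFT, §2]). This means that there are $\lambda>0$ and matrices $L_T$ with
$$|L_T|=1,\qquad L_T|_T=0,\qquad \operatorname{tr}(L_T\Pi(S))\ge\lambda|S-T|^2\qquad(S,T\in G).\tag{QEC}$$

The condition holds in a $C^2$ neighbourhood of the area integrand [DT], and for the further examples in [DFT]. It also holds if $k=1$ and $F(\nu^\perp)=\varphi(\nu)$ for a smooth uniformly convex norm $\varphi$. In that case $I-\Pi(\nu^\perp)=\nabla\varphi(\nu)\otimes\nu/\varphi(\nu)$, and for unit vectors $e,\nu$,
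$$\operatorname{tr}\big((I-\Pi(e^\perp))\Pi(\nu^\perp)\big)=1-\frac{\nabla\varphi(\nu)\cdot e}{\varphi(e)}\,\frac{\nabla\varphi(e)\cdot\nu}{\varphi(\nu)}\ge c\min_\pm|\nu\pm e|^2 .$$

A *mobility* is a smooth map $\mathsf M$ from $G$ to the symmetric positive definite $n\times n$ matrices. We study motion with velocity $v=\mathsf M(S)H$, up to tangential terms.

**Definition.** Let $J$ be an interval. A family $(\mu_t)_{t\in J}$ of Radon measures on $U$ is an *integral $(F,\mathsf M)$-Brakke flow*, or simply a *flow*, if the following hold, with the usual measurability in $t$.

1. For a.e. $t$, $\mu_t$ is the energy measure of an integral varifold with locally bounded first variation and $\mathbf H^s=0$.
2. For compact $K\subset U$ and $J'\subset J$, we have $\sup_{J'}\mu_t(K)+\int_{J'}\int_K|H|^2d\mu_t\,dt<\infty$.
3. For $t_1<t_2$ in $J$ and $0\le\phi\in C^1_c(U\times J)$,
$$\mu_{t_2}(\phi)-\mu_{t_1}(\phi)\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi-\phi\,H\cdot v+\nabla\phi\cdot(I-\Pi(S))v\big)\,d\mu_t\,dt.\tag{1.1}$$

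For $F=1$ and $\mathsf M=I$ this is Brakke's inequality.

We write $\iint$ for integration against $d\mu_t\,dt$. The *support* $\Sigma$ is the closure in $U\times J$ of $\bigcup_t\operatorname{spt}\mu_t\times\{t\}$. For $p=(z,t)$, put $W_r(p)=B_r(z)\times(t-r^2,t+r^2)$. The rescaled family $\mu^{p,r}_s=r^{-m}\mu_{t+r^2s}(z+r\,\cdot)$ is again a flow.

### 1.2 Results

Let $Q\ge1$ be an integer, $\Lambda>0$ and $0<\sigma<1$. A flow on $B_1\times[-1,1]$ is *$(Q,\Lambda,\sigma)$-admissible for $T\in G$* if $\theta\ge Q$ almost everywhere and
$$\sup_t\mu_t(B_1)\le\Lambda,\qquad \frac{\mu_{-1}(B_1)}{\mu_T(B_1)}\le Q+1-\sigma,\qquad \frac{\mu_1(B_{1/2})}{\mu_T(B_{1/2})}\ge Q-1+\sigma .$$
In the main case $Q=1$, the condition on $\theta$ is automatic. The last two conditions then say that the flow starts with less than two sheets and does not vanish. The *excess* relative to an affine plane $a+T$ is
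$$E(a+T)=\Big(\iint_{W_1(0)}\operatorname{dist}(z,a+T)^2\Big)^{1/2}.$$

**Theorem A (ε-regularity).** There is $\varepsilon=\varepsilon(F,\mathsf M,Q,\Lambda,\sigma)>0$ with the following property. Suppose a flow is $(Q,\Lambda,\sigma)$-admissible for $T$ and $E:=E(T)\le\varepsilon$. Then there is a smooth map
$$u:(T\cap B_{2/3})\times(-\tfrac12,\tfrac12)\to\ker\Pi(T)$$
whose graphs $\Gamma_t=\{x+u(x,t)\}$ move classically with velocity $\mathsf M(S)H$, and
$$\mu_t=Q\,F(S)\,\mathcal H^m\llcorner\Gamma_t\quad\text{in }B_{1/2},\text{ for every }|t|<\tfrac12 .$$
Moreover $\|u\|_{C^l}\le C(l,F,\mathsf M,Q)\,E$ for every $l$.

Call $p\in\Sigma$ *regular* if, in a space-time neighbourhood of $p$, the flow is a smooth classical solution with constant multiplicity. The remaining points of $\Sigma$ form a relatively closed set $\operatorname{Sing}$, with time slices $\operatorname{Sing}_t$.

**Theorem B (partial regularity).** Consider any flow on an open time interval.

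1. The regular set is open and dense in $\Sigma$.
2. For a.e. $t$, $\mathcal H^m$-almost every point of $\operatorname{Sing}_t$ has multiplicity at least $2$. In particular, if the flow has unit density, then $\mathcal H^m(\operatorname{Sing}_t)=0$ for a.e. $t$.

**Theorem C (perpendicularity).** If $V$ is integral and $\delta_FV$ is locally bounded, then $H(z)\perp S(z)$ for $\mu$-a.e. $z$.

Antonini, De Rosa, Morini and Stuvard [ADMS, §1.3] proved the following existence theorem. Let $\varphi$ and $\mathfrak m$ be norms, with $\varphi$ strictly convex and $C^1$. Start from a set of finite perimeter that is non-fattening in measure, in their sense. Then the reduced boundaries of the flat flow with surface tension $\varphi$ and mobility $\mathfrak m$ form a unit-density Brakke flow. Their Brakke inequality is (1.1) with $F=\varphi$ and $\mathsf M=\mathfrak m\varphi I$. Theorem B therefore gives the anisotropic version of Ilmanen's partial regularity theorem [I].

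**Corollary D.** Suppose in addition that $\varphi$ and $\mathfrak m$ are smooth away from the origin and that $\varphi$ is uniformly convex. Then, for a.e. $t>0$, this flat flow is smooth in a space-time neighbourhood of every point of the closure of its reduced boundary, except on a closed $\mathcal H^{n-1}$-null set.

### 1.3 Previous results

**The area functional.** Here ε-regularity, almost everywhere regularity and perpendicularity are due to Brakke [Br]. Kasai and Tonegawa [KT] and Tonegawa [T2] gave a new, complete proof of the regularity theorems. See also White [W], Stuvard–Tonegawa [ST] and De Philippis–Gasparetto–Schulze [DGS]. Brakke uses the elliptic monotonicity formula, and the later proofs use Huisken's. Allard [A1] showed that the elliptic formula essentially characterises area.

**Static anisotropic varifolds.** Allard [A2] proved regularity in codimension one assuming a lower density bound, and De Rosa and Tione [DT] treated Lipschitz graphs. The anisotropic Michael–Simon inequality was proved in increasing generality by De Philippis–Pigati [DP], Firester–Tsiamis [FT] and De Philippis–Gennaioli–Pigati–Rindler [DGPR]. De Rosa, Firester and Tsiamis [DFT] then proved Allard's theorem under (QEC), for $H\in L^p$ with $p>m$ and $p\ge2$. For $m\ge2$ this does not apply to the time slices of a flow, where $H$ is only in $L^2$.

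Kolasiński and Santilli [KS] proved perpendicularity in codimension one, for bounded $H$, on the unit-density part. Theorem C removes these three restrictions.

**Anisotropic flows.** Tonegawa [T1] constructed Brakke flows from generic level sets, and [ADMS] did so for prescribed non-fattening data. The flows of [ADMS] are shown there to have perpendicular mean curvature. To my knowledge, no ε-regularity or almost everywhere regularity theorem was known for anisotropic Brakke flows, even for surfaces in $\mathbb R^3$ with $F$ close to area.

Like the theorems of [Br, KT], Theorem A is interior in time. We do not treat end-time regularity, forcing terms or position-dependent integrands.

### 1.4 Method

Bourni and Volkmann [BV] observed that Allard's theory does not need the first variation to be a measure. It is enough that it be a divergence with a small coefficient:
$$\delta V(X)\le K\rho^\alpha\int\|DX\circ S\|\,d\|V\|\qquad\text{for }X\text{ supported in a ball of radius }\rho .$$

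We treat anisotropy as an error of this kind. In coordinates adapted to a plane $T$, it produces such a term with the tilt $|S-T|$ in place of $K\rho^\alpha$. The tilt is small only on average, so the monotonicity argument of [BV] is not available. On horizontal vector fields, however, the coefficient is $|S-T|^2$. We keep this error in divergence form and invert it by Calderón–Zygmund theory, as in Allard's strong constancy lemma [A2].

Combined with integrality, this gives strong convergence of blow-ups (Lemma 3.1) and a quadratic bound on the mass defect of each time slice (Lemma 4.1). These replace the Lipschitz approximation and Brakke's "popping soap film" lemma. The outer blow-up scheme follows [KT].

Apart from classical results, the proofs of Theorems A–C use only the following input.

**Theorem ([DGPR, Theorem 1.1]).** Let $\mathcal K$ be a compact convex set of $n\times n$ matrices, all of rank at least $m$. Let $\nu=\vartheta\,\mathcal H^m\llcorner M$ be a finite positive measure with $\mathcal H^m(M)<\infty$, and let $Y:M\to\mathcal K$ be Borel. If the row-wise divergence $\operatorname{div}(Y\nu)$ is a finite measure, then
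$$\nu(\mathbb R^n)\le C(\mathcal K)\,\mathcal H^m(M)^{1/m}\,|\operatorname{div}(Y\nu)|(\mathbb R^n).$$

Constants $c,C$ may depend on $F,\mathsf M,Q$ and on fixed radii and cutoffs. They are uniform in the reference plane. The total mass of a measure is written $\|\cdot\|$.

## 2. Estimates for one varifold

### 2.1 Adapted coordinates

Fix an affine plane $a+T$ with $a\perp T$. Write
$$z=a+x+y,\qquad x\in T,\quad y\in\ker\Pi(T),$$
and identify these two spaces with $\mathbb R^m$ and $\mathbb R^k$ by orthonormal bases. Then $\operatorname{dist}(z,a+T)\le|y|\le C\operatorname{dist}(z,a+T)$.

Vectors split as $v=(v_x,v_y)$. We regard $H$ and gradients as covectors and split them by restriction, so that $H\cdot v=H_x\cdot v_x+H_y\cdot v_y$. In particular, $H_x$ is the orthogonal projection of $H$ to $T$. Put
$$D_r=\{|x|<r\},\qquad Z_{r,h}=D_r\times\{|y|<h\},\qquad Z_r=Z_{r,r},\qquad \tau=|S-T| .$$
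We normalise $dx$ to be $F(T)$ times Lebesgue measure, so that $dx=\mu_T$.

If $S$ is the graph of $P\in\mathbb R^{k\times m}$, let $f(P)$ be its energy per unit $dx$. Thus $f(0)=1$. Every projection onto $S$ has the block form below for some $R$, and vertical variations identify $R$:
$$\Pi(S)=\begin{pmatrix}\Pi_{xx}&\Pi_{xy}\\ \Pi_{yx}&\Pi_{yy}\end{pmatrix}=\begin{pmatrix}I-RP&R\\ P(I-RP)&PR\end{pmatrix},\qquad R=\frac{Df(P)^t}{f(P)} .\tag{2.1}$$
Our choice of coordinates gives $R=0$ at $P=0$, so $Df(0)=0$. Set
$$\mathcal A=D^2f(0),\qquad \mathcal L\zeta=\operatorname{div}(\mathcal AD\zeta).$$
Let $\beta(S)=1/f(P)$, with $\beta(S)=0$ if $S$ is not a graph. This is a bounded function. For all $S\in G$,
$$\beta=1+O(\tau^2),\quad \Pi_{xx}=I+O(\tau^2),\quad \Pi_{yx}=O(\tau),\quad \Pi_{xy}^t=\mathcal A\Pi_{yx}+O(\tau^2).\tag{2.2}$$
These estimates follow from (2.1) for small $\tau$, and from boundedness otherwise.

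When a sequence of planes $a_i+T_i$ converges to $T$, we describe the $i$-th varifold in the coordinates of the $i$-th plane, and choose the bases to converge.

**Lemma 2.1.**

1. $\Pi(T)L_T=0$.
2. $\langle\mathcal A(e\otimes\xi),e\otimes\xi\rangle\ge c|e|^2|\xi|^2$ for $e\in\mathbb R^k$ and $\xi\in\mathbb R^m$.
3. If $V$ is integral with locally bounded $\delta_FV$, and $0\le\phi\in C_c^1(U)$, then
$$\int\phi\,d\mu\le C\mu(\{\phi>0\})^{1/m}\Big(\int|\nabla\phi|\,d\mu+\int\phi\,d|\mathbf H|\Big).\tag{2.3}$$

These facts are essentially known (see [DFT]). We include the short proofs.

*Proof.* Write $L_T=\begin{pmatrix}0&b\\0&d\end{pmatrix}$. By (2.1),
$$\operatorname{tr}(L_T\Pi(S))=\operatorname{tr}(bP)+\langle dP,\mathcal AP\rangle+O(|P|^3).$$
So (QEC) forces $b=0$, which is (1). It also gives $\langle dP,\mathcal AP\rangle\ge c|P|^2$.

Hence, for unit $\xi\in T$, the quadratic form $e\mapsto\langle\mathcal A(e\otimes\xi),e\otimes\xi\rangle$ is nondegenerate. It depends continuously on the pair $(T,\pm\xi)$, and these pairs form a compact connected set. If $T$ minimises $F$, then the adapted coordinates are orthogonal and $f(P)\ge\sqrt{\det(I+P^tP)}$, so the form is positive. This proves (2).

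Suppose that an average $\int\Pi(S)\,d\pi(S)$ has rank less than $m$, and choose $T$ containing its image. Then $L_T$ annihilates the average, so (QEC) gives $\pi=\delta_T$. This is impossible because $\Pi(T)$ has rank $m$. The theorem of [DGPR] therefore applies to $\nu=\phi\mu$ and $Y=\Pi(S)^t$. Since $\theta\ge1$, it gives (2.3). ∎

### 2.2 Three test fields

A *vertical cutoff* for $Z_{r,h}$ is a smooth function $\gamma(y)\in[0,1]$ that has compact support in $\{|y|<h\}$ and equals $1$ near $0$. For a function $g$ on $Z_{r,h}$, put
$$N[g](x)=\sum_{y:\,(x,y)\in M\cap Z_{r,h}}\theta(x,y)\,g(x,y).$$
By the area formula, $N[g]\,dx=x_\#(g\beta\mu)$.

**Lemma 2.2.** Let $V$ be integral in $U$, with locally bounded $\delta_FV$. For $\eta\in C^1_c(U)$,
$$\int\eta^2\tau^2d\mu\le C\int|\nabla\eta|^2|y|^2d\mu+C\int\eta^2|y|\,d|\mathbf H| .\tag{2.4}$$

Let $Z=Z_{r,h}\subset U$ have finite $\mu+|\mathbf H|$ measure, and let $g\in C^1(\overline Z)$ vanish near $\{|y|=h\}$. Then $\nabla N[g]=\operatorname{div}A+b$ in $D_r$, for measures $A,b$ with
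$$\|A\|\le C\int_Z|g|\tau^2d\mu,\qquad b=x_\#\big[(\Pi_{xx}^t\nabla_xg+\Pi_{yx}^t\nabla_yg)\mu+g\,\mathbf H_x\big].\tag{2.5}$$

If $\gamma$ is a vertical cutoff, $\zeta\in C_c^2(D_r,\mathbb R^k)$ and $K=\operatorname{spt}(\gamma\zeta)$, then
$$\Big|\int\gamma\zeta\cdot d\mathbf H_y-\int\gamma\,y\cdot\mathcal L\zeta\,d\mu\Big|\le C\|\zeta\|_{C^2}\Big(\int_K(\tau^2+|y|^2)\,d\mu+\int_K|y|\,d|\mathbf H|\Big).\tag{2.6}$$

*Proof.* Inequality (2.4) is the Caccioppoli inequality of [DT]. For $X=\eta^2L_Ty$ we have
$$\operatorname{tr}(DX\,\Pi)\ge\lambda\eta^2\tau^2-2|\eta||\nabla\eta|\,|\Pi(S)L_Ty| .$$
By Lemma 2.1(1), $|\Pi(S)L_Ty|\le C\tau|y|$. Now use Young's inequality.

For (2.5), take $X=g\,(\xi(x),0)$ with $\xi\in C^1_c(D_r,\mathbb R^m)$. The first variation identity becomes
$$\int N[g]\operatorname{div}\xi\,dx+\int\xi\cdot db=\int g\operatorname{tr}\big(D\xi\,(\beta I-\Pi_{xx})\big)\,d\mu .$$
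The right side defines $A$, and $\beta I-\Pi_{xx}=O(\tau^2)$. This is the divergence-form error of §1.4.

For (2.6), take $X=\gamma\,(-(\mathcal AD\zeta)^ty,\ \zeta)$. The terms containing $\nabla\gamma$ are $O(|y|^2)\|\zeta\|_{C^2}$. Hence
$$\operatorname{tr}(DX\,\Pi)=\gamma\big(-y\cdot\mathcal L\zeta-\langle\mathcal AD\zeta,\Pi_{yx}\rangle+\langle D\zeta,\Pi_{xy}^t\rangle\big)+O(\tau^2+|y|^2)\|\zeta\|_{C^2}.$$
By (2.2) and the symmetry of $\mathcal A$, the two inner products cancel up to the same error. ∎

### 2.3 Inverting a divergence-form error

Part (b) below is Allard's strong constancy lemma [A2], with the proof of [DR, DDG]. Part (a) is a quantitative companion.

**Lemma 2.3.**

(a) Let $w\in L^1(D_r)$ satisfy $\nabla w=\operatorname{div}A+b$, and put $\delta=\|A\|+\|b\|$. There is a constant $\bar w$ such that
$$\Big|\int(w-\bar w)\zeta\,dx\Big|\le C\delta\|\zeta\|_{C^1},\qquad \big|D_{r/2}\cap\{|w-\bar w|>s\}\big|\le\frac{C\delta}s$$
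for all $\zeta\in C_c^1(D_r)$ and $s>0$. The constant $C$ is locally uniform in $r>0$.

(b) Let $0\le w_i\in L^1$ satisfy $\nabla w_i=\operatorname{div}A_i+b_i$, with $w_i,A_i,b_i$ supported in a fixed compact set. If $\|A_i\|\to0$ and $\sup\|b_i\|<\infty$, then $(w_i)$ is precompact in $L^1$.

*Proof.* Let $\mathcal N$ be the gradient of the fundamental solution of the Laplacian on $\mathbb R^m$. For compactly supported data, $w-\mathcal N*b=\mathcal N*\operatorname{div}A$. Applying the Calderón–Zygmund weak $(1,1)$ estimate to mollifications and passing to the limit gives
$$|\{|w-\mathcal N*b|>s\}|\le C\|A\|/s .\tag{2.7}$$

(a) Fix $\chi\in C_c^\infty(D_r)$ with $\int\chi\,dx=1$, and put $\bar w=\int w\chi\,dx$. For smooth $\zeta$, Bogovskii's operator [Bo] gives $\xi\in C_c^\infty(D_r,\mathbb R^m)$ with
$$\operatorname{div}\xi=\zeta-\chi\int\zeta\,dx,\qquad \|\xi\|_{C^1}\le C\|\xi\|_{W^{2,2m}}\le C\|\zeta\|_{C^1}.$$
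Testing the equation with $\xi$ proves the first estimate.

Next take $\eta\in C_c^\infty(D_r)$ equal to $1$ on $D_{3r/4}$. Then
$$\nabla(\eta(w-\bar w))=\operatorname{div}(\eta A)+(\eta b-A\nabla\eta)+(w-\bar w)\nabla\eta .$$
The convolution of $\mathcal N$ with the middle term has $L^1(D_r)$ norm at most $C\delta$. Its convolution with the last term is bounded by $C\delta$ on $D_{r/2}$, by the first estimate. Now (2.7) gives the second estimate.

(b) Since $\mathcal N\in L^1_{\rm loc}$, the sequence $\mathcal N*b_i$ is precompact in $L^1_{\rm loc}$. The remainder $h_i=w_i-\mathcal N*b_i$ tends to zero in distributions, and by (2.7) in measure. Its negative part is at most $|\mathcal N*b_i|$, so it is locally uniformly integrable and tends to zero in $L^1_{\rm loc}$. For test functions $\zeta\ge0$ we conclude that
$$\int\zeta|h_i|=\int\zeta h_i+2\int\zeta\,(h_i)_-\to0 .\qquad∎$$

## 3. Strong convergence of blow-ups

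**Lemma 3.1.** Let $a_i+T_i\to T$ and $0<E_i\to0$. Let $V_i$ be integral varifolds in $Z_r$ with $\mu_i\rightharpoonup Q\mu_T$ and $\mu_i(\{\theta_i<Q\})\to0$. Assume that
$$\|\mu_i\|+\|\mathbf H_i\|+E_i^{-2}\Big(\int|y|^2d\mu_i+\int|y|\,d|\mathbf H_i|\Big)$$
is bounded. Put $\tilde y=y/E_i$ and fix a vertical cutoff $\gamma$. Then, along a subsequence, there is $u\in L^2(D_r,\mathbb R^k)$ such that
$$\tilde y\,\mu_i\rightharpoonup Qu\,\mu_T,\qquad|\tilde y|^2\mu_i\rightharpoonup Q|u|^2\mu_T\qquad\text{in }Z_r .$$
Moreover $N_i[\gamma]\to Q$ in $L^1_{\rm loc}(D_r)$, and $|D'\cap\{N_i[\gamma]\ne Q\}|\to0$ for every $D'\Subset D_r$.

*Proof.* On a compact subset of $Z_r\setminus\{y=0\}$, both $\mu_i$ and $|\mathbf H_i|$ have mass $O(E_i^2)$. By (2.3), the $\mu_i$-mass of such a set is in fact $O(E_i^{2+2/m})$. Also, (2.4) gives $\int_K\tau^2d\mu_i=O(E_i^2)$ for compact $K\subset Z_r$. It follows that
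$$\int_K(1+|\tilde y|^2)\big(\tau^2+\mathbf 1_{\{|y|\ge s\}}\big)\,d\mu_i\to0\qquad\text{for every }s>0.\tag{3.1}$$
Indeed, for any $s'<s$, the region $|y|\ge s'$ contributes $o(1)$, and the region $|y|<s'$ contributes at most $C(E_i^2+s'^2)$.

Apply (2.5) to $g=\zeta(x)\gamma(y)q(\tilde y)$, where $0\le\zeta\in C_c^1(D_r)$ and $q$ is a nonnegative polynomial of degree at most two. By (3.1), $\|A_i\|\to0$. With $K=\operatorname{spt}(\zeta\gamma)$,
$$\|b_i\|\le C\int_K\Big(1+|\tilde y|^2+(1+|\tilde y|)\frac{\tau}{E_i}\Big)d\mu_i+C\int(1+|\tilde y|^2)\,d|\mathbf H_i|\le C .$$
By Lemma 2.3(b), $N_i[\gamma q(\tilde y)]$ is precompact in $L^1_{\rm loc}$. By linearity, this holds without the sign condition on $q$.

Pass to a subsequence such that
$$N_i[\gamma]\to n_0,\qquad N_i[\gamma\tilde y]\to n_1,\qquad N_i[\gamma|\tilde y|^2]\to n_2\qquad\text{in }L^1_{\rm loc}.$$
By (3.1) and (2.2), the measures $\mu_i$, $\tilde y\mu_i$ and $|\tilde y|^2\mu_i$ converge to $n_0\mu_T$, $n_1\mu_T$ and $n_2\mu_T$. In particular $n_0=Q$.

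Remove from $D'$ the projections of $M_i\cap\{\theta_i<Q\}$ and $M_i\cap\{0<\gamma<1\}$, and also the set $\{|N_i[\gamma]-Q|\ge1\}$. The removed set has measure tending to zero. Above each remaining point, $M_i\cap\{\gamma>0\}$ has exactly one point, and its multiplicity is $Q$. There we have $N_i[\gamma]=Q$ and
$$Q\,N_i[\gamma|\tilde y|^2]=|N_i[\gamma\tilde y]|^2 .$$
Hence $Qn_2=|n_1|^2$, and we take $u=n_1/Q$. ∎

## 4. Perpendicularity and the mass defect

From now on $\rho=1/40$, so that $Z_{8\rho}\subset B_{1/2}$ whenever $|a|\le\rho$.

### Proof of Theorem C

As in [Br, Chapter 5], we first prove a decay estimate for the tilt and then use integrality.

Take a $\mu$-typical point as origin, and put $T=S(0)$, $Q=\theta(0)$ and $h=H(0)$. The rescaled varifolds have energy measures $\mu_r=r^{-m}\mu(r\,\cdot)$ and first variation measures $\mathbf H_r=r^{1-m}\mathbf H(r\,\cdot)$. By rectifiability and differentiation of measures, as $r\to0$,
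$$\mu_r\rightharpoonup Q\mu_T,\qquad\mu_r(B_1\cap\{\theta\ne Q\})\to0,\qquad|\mathbf H_r-rh\mu_r|(B_1)=o(r).\tag{4.1}$$
Let $e(r)^2$ be the minimum of $\int_{B_1}\operatorname{dist}(z,\cdot)^2d\mu_r$ over affine $m$-planes. Then $e(r)\to0$, and the minimising planes converge to $T$. We use coordinates adapted to them.

**Step 1: decay.** We claim that there is $C_0$ such that, for all small $\kappa>0$ and all $\epsilon>0$,
$$\limsup_{r\to0}\frac{e(\kappa r)}{e(r)+\epsilon r^{1/2}}\le C_0\kappa .\tag{4.2}$$

Take $r_i\to0$ and put $E_i=e(r_i)+\epsilon r_i^{1/2}$. Then $|\mathbf H_{r_i}|(B_1)=O(E_i^2)$, so Lemma 3.1 applies in $Z_{4\rho}$. The limit satisfies $\|u\|_{L^2}\le C$, with $C$ independent of $\epsilon$. Dividing (2.6) by $E_i$ shows that $\mathcal Lu=0$.

Let $\ell$ be the affine Taylor polynomial of $u$ at $0$. By Lemma 2.1(2) and interior estimates, $|u-\ell|\le C|x|^2$ on $D_\rho$. Using $\{y=E_i\ell(x)\}$ as a comparison plane, we obtain
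$$\limsup_i\frac{e(\kappa r_i)^2}{E_i^2}\le Q\kappa^{-m-2}\int_{D_{C\kappa}}|u-\ell|^2dx\le C\kappa^2 .$$
This proves (4.2).

Fix $\kappa$ with $C_0\kappa^{1/2}<1/2$, and put $q_l=\kappa^{-l/2}e(\kappa^l)$. For each $\epsilon$, we have $q_{l+1}\le(q_l+\epsilon)/2$ for large $l$. Hence $q_l\to0$. Along $r=\kappa^l$, estimates (2.4) and (4.1) now give
$$e(r)^2+\int_{Z_\rho}\tau^2d\mu_r=o(r).\tag{4.3}$$

**Step 2: integrality.** Let $\gamma$ be a vertical cutoff for $Z_\rho$, and let $w_r=N[\gamma]$ for the rescaled varifold. By Lemma 3.1, along a subsequence, $w_r\to Q$ in $L^1(D_\rho)$, and $w_r=Q$ outside a set of measure $o(1)$.

Let $h'$ be the orthogonal projection of $h$ to $T$. By (2.5), (4.1) and (4.3),
$$\nabla w_r=\operatorname{div}A_r+b_r,\qquad\|A_r\|+\|b_r-rQh'\,dx\|=o(r).$$
Apply Lemma 2.3(a) to $w_r-rQ\,h'\cdot x$. It gives constants $c_r$ such that
$$\frac{w_r-c_r}{r}\to Q\,h'\cdot x\qquad\text{in measure on }D_{\rho/2}.$$
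Thus $Q\,h'\cdot x$ is the limit in measure of the constants $(Q-c_r)/r$. Therefore $h'=0$. ∎

Theorem C implies that, for every reference plane,
$$|H_x|\le\tau|H|\qquad\mu\text{-a.e.}\tag{4.4}$$

**Lemma 4.1 (mass defect).** Let $V$ be an integral varifold of finite mass in $Z_{r,h}$, supported in $\{|y|\le h/2\}$, with $\mathbf H=H\mu$ finite. Put $\delta=\int(\tau^2+\tau|H|)\,d\mu$. There is an integer $q\ge0$ such that
$$\Big|\int\zeta(x)\,d\mu-q\int\zeta\,dx\Big|\le C\delta\|\zeta\|_{C^1}\qquad\text{for all }\zeta\in C^1_c(D_r).\tag{4.5}$$
Suppose also that $|\int\chi(x)\,d\mu-Q|\le1/2$ for some $\chi\in C^1_c(D_r)$ with $\int\chi\,dx=1$. Then (4.5) holds with $q=Q$, and with $C$ depending also on $\|\chi\|_{C^1}$.

*Proof.* The function $w=N[1]$ is integer valued. By (2.5) and (4.4), $\nabla w=\operatorname{div}A+b$ with $\|A\|+\|b\|\le C\delta$. The second estimate of Lemma 2.3(a) shows that $|w-\bar w|\le C\delta$ on a set of positive measure. So $\bar w$ is within $C\delta$ of an integer $q\ge0$. The first estimate and $\beta=1+O(\tau^2)$ then give (4.5).

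Under the additional assumption, $|q-Q|\le1/2+C\delta$. Since $q-Q$ is an integer, $|q-Q|\le2C\delta$. ∎

## 5. First estimates for flows

By (1.1), the formula
$$\int\phi\,d\mathfrak D=\iint\big(\partial_t\phi-\phi\,H\cdot v+\nabla\phi\cdot(I-\Pi)v\big)\tag{5.1}$$
defines a nonnegative distribution on $U\times\operatorname{int}J$. So $\mathfrak D$ is a nonnegative Radon measure supported in $\Sigma$. Identity (5.1) holds for all $\phi\in C_c^1(U\times\operatorname{int}J)$, of either sign.

Applying (1.1) to $\phi^2$ and using Young's inequality gives
$$\mu_{t_2}(\phi^2)+c\int_{t_1}^{t_2}\!\!\int\phi^2|H|^2d\mu_t\,dt\le\mu_{t_1}(\phi^2)+C\int_{t_1}^{t_2}\!\!\int(|\nabla\phi|^2+|\phi\,\partial_t\phi|)\,d\mu_t\,dt.\tag{5.2}$$

**Lemma 5.1 (clearing out).** If $p\in\Sigma$ and $\overline{W_r(p)}\subset U\times J$, then $\iint_{W_r(p)}1\ge c_0r^{m+2}$.

*Proof.* We use De Giorgi's iteration. Assume $p=0$ and $r=1$. Put
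$$r_l=\tfrac12+2^{-l-1},\qquad s=\tfrac12(r_l+r_{l+1}),\qquad Y_l=\iint_{W_{r_l}}1 .$$
By (5.2),
$$\sup_{|t|<s^2}\mu_t(B_s)+\iint_{W_s}|H|^2\le C4^lY_l .$$
By (2.3), for a.e. $t$,
$$\mu_t(B_{r_{l+1}})\le C\mu_t(B_s)^{1/m}\int_{B_s}(2^l+|H|)\,d\mu_t .$$
Integrating in time and using Cauchy–Schwarz gives $Y_{l+1}\le C8^lY_l^{1+1/m}$.

If $Y_0$ is small enough, induction yields $Y_l\le8^{-ml}Y_0$. Then $4^lY_l\to0$, so $\mu_t(B_{1/2})=0$ for all $|t|<1/4$. This contradicts $0\in\Sigma$. ∎

For a flow on $B_1\times[-1,1]$, this has the following consequence. If $p=(z,t)\in\Sigma$, $W_s(p)\Subset W_1$ and $\operatorname{dist}(z,a+T)\ge2s$, then
$$E(a+T)^2\ge c_0s^{m+4}.\tag{5.3}$$

Call a flow *standard for $T$* if it is $(Q,\Lambda_0,\frac12)$-admissible for $T$, where $\Lambda_0=(Q+1)\max_{S\in G}\mu_S(B_1)$.

**Lemma 5.2.** Let the flows $\mu^i$ be $(Q,\Lambda,\sigma)$-admissible for $T_i$. Suppose $a_i+T_i\to T\in G$ and $E_i:=E(a_i+T_i)\to0$. Then:

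1. $\operatorname{dist}(z,T)\to0$ uniformly on $\Sigma_i\cap K$, for each compact $K\subset W_1$.
2. $\mu^i_t(\phi)\to Q\mu_T(\phi)$ locally uniformly in $t\in(-1,1)$, for each $\phi\in C_c(B_1)$.
3. If $\Sigma_i\ni p_i\to p$, $W_r(p)\Subset W_1$ and $T_i'\to T$, then $(\mu^i)^{p_i,r}$ is standard for $T'_i$ for large $i$.

*Proof.* Part (1) follows from (5.3), and (3) follows from (1) and (2). It suffices to prove (2) along a subsequence.

By (5.2), $\iint|H|^2$ is bounded on $B_R\times[-1,1]$ for each $R<1$. By (2.4), $\iint\tau^2\to0$ on these sets.

Fix $R$ close to $1$, put $h=(1-R)/2$, and let $\gamma$ be a vertical cutoff for $Z_{R,h}$. For $0\le\zeta\in C_c^1(D_R)$,
$$|\nabla(\zeta\gamma)\cdot(I-\Pi)v|\le C(\tau+|y|)|H| .$$
Therefore (1.1) gives
$$\mu^i_{t_2}(\zeta\gamma)\le\mu^i_{t_1}(\zeta\gamma)+o(1),\qquad\text{uniformly in }-1\le t_1<t_2\le1.\tag{5.4}$$

Along a subsequence, $\int_{Z_{R,h}}(\tau^2+\tau|H|)\,d\mu^i_t\to0$ for a.e. $t$. For such $t$, part (1) and Lemma 4.1 give integers $q_i(t)$ with
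$$\mu_t^i(\zeta\gamma)-q_i(t)\int\zeta\,dx\to0\qquad\text{for every }\zeta\in C_c^1(D_R).$$

Choose $0\le\zeta\le1$ with $\int\zeta\,dx$ close to $\mu_T(B_1)$. Then (5.4) and the mass bound at time $-1$ give $q_i(t)\le Q$ for large $i$.

Next, $\mu^i_1(K)\to0$ for compact $K\subset B_1\setminus T$. This follows from (5.2) with a cutoff that is supported away from $T$ and vanishes at time $-1$. Choose $\zeta=1$ near $\overline D_{1/2}$, with $\int\zeta\,dx$ close to $\mu_T(B_{1/2})$. Then (5.4) and the mass bound at time $1$ give $q_i(t)\ge Q$ for large $i$.

Thus $\mu^i_t(\zeta\gamma)\to Q\int\zeta\,dx$ for a.e. $t$. By (5.4), the convergence is locally uniform in $t$. Since $R$ can be arbitrarily close to $1$, this and (1) prove (2). ∎

## 6. Decay of the excess

Put $\hat Z_s=Z_s\times(-s^2,s^2)$ and $\hat D_s=D_s\times(-s^2,s^2)$.

In the situation of Lemma 5.2, we have $|y|\le\rho$ on $\Sigma_i\cap\hat Z_{8\rho}$ for large $i$. Within this cylinder, test functions therefore need compact support only in $(x,t)$. We omit the vertical cutoff, which equals $1$ near the support of the flow.

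**Lemma 6.1 (energy estimate).** In the situation of Lemma 5.2, for large $i$,
$$\iint_{\hat Z_{2\rho}}(|H|^2+\tau^2)+\mathfrak D(\hat Z_{2\rho})\le CE_i^2 .$$

*Proof.* Drop the index $i$, and put
$$\Phi(s)=\iint_{\hat Z_s}|H|^2+\mathfrak D(\hat Z_s),\qquad\Psi(s)=\iint_{\hat Z_s}\tau^2 .$$
Let $2\rho\le s<s'\le8\rho$ and $d=s'-s$. Choose $0\le\zeta\in C_c^\infty(\hat D_{s'})$ with $\zeta=1$ on $\hat D_s$ and $\|\zeta\|_{C^2}\le Cd^{-2}$.

Since $\zeta$ does not depend on $y$, we have $\nabla\zeta\cdot(I-\Pi(T))v=0$. So (5.1) gives
$$c\,\Phi(s)\le\iint\partial_t\zeta+Cd^{-2}\iint_{\hat Z_{s'}}\tau|H| .$$
By Lemma 5.2(2), Lemma 4.1 applies with $q=Q$ to almost every slice, with one fixed $\chi\in C_c^1(D_\rho)$. Apply it to the test function $\partial_t\zeta(\cdot,t)$ and integrate in time. Since $\int\partial_t\zeta\,dx\,dt=0$, we obtain
$$\Phi(s)\le Cd^{-2}\big(\Psi(s')+\sqrt{\Psi(s')\Phi(s')}\big).$$
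On the other hand, (2.4) gives
$$\Psi(s)\le C\big(d^{-2}E^2+E\sqrt{\Phi(s')}\big).$$

Combine these inequalities through the midpoint of $s$ and $s'$, and use Young's inequality. The result is
$$\Phi(s)\le\tfrac12\Phi(s')+Cd^{-8}E^2 .$$
Since $\Phi(8\rho)<\infty$, the standard iteration lemma [G, Chapter V, Lemma 3.1] gives $\Phi(4\rho)\le CE^2$. The bound for $\Psi(2\rho)$ follows. ∎

**Proposition 6.2.** There are $\varepsilon_0>0$, $\kappa\in(0,1/2)$ and $C_1$ with the following property. Suppose a flow is standard for $T$, $0\in\Sigma$, and $E:=E(a+T)\le\varepsilon_0$. Then there is an affine plane $a'+T'$ with
$$|a'-a|+|T'-T|\le C_1E$$
such that $\mu^{0,\kappa}$ is standard for $T'$ and has excess at most $\kappa^{3/4}E$ relative to $a'/\kappa+T'$.

*Proof.* The constants $\kappa$ and $C_1$ are fixed in Step 3 by linear estimates alone. Suppose the statement fails for a sequence with $E_i\to0$. By (5.3), $a_i\to0$, and we may assume $T_i\to T$. Lemmas 5.2 and 6.1 apply. By Lemma 5.2(3), the unchanged plane works for large $i$ if $E_i=0$. So assume $E_i>0$, and put $\tilde y=y/E_i$.

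**Step 1: convergence.** Let $\zeta\in C^1_c(D_{2\rho})$, let $g$ be one of $\tilde y_1,\dots,\tilde y_k,|\tilde y|^2$, and set
$$G_i(t)=\int_{Z_{2\rho}}\zeta g\,d\mu^i_t,\qquad|t|<4\rho^2 .$$
These functions are bounded in $L^1$. Testing (5.1) with $\psi(t)\zeta g$ bounds the mass of the distributional derivative $G_i'$ by
$$C\sup|\zeta g|\Big(\mathfrak D(\hat Z_{2\rho})+\iint_{\hat Z_{2\rho}}|H|^2\Big)+C\iint_{\hat Z_{2\rho}}|\nabla(\zeta g)||H| .$$
We have $|\zeta g|\le CE_i^{-2}$ and $|\nabla(\zeta g)|\le C(1+|\tilde y|)/E_i$. By Lemma 6.1, the displayed quantity is bounded.

Thus $G_i$ is bounded in $BV$, and hence in $L^\infty$. Along a subsequence it converges a.e., simultaneously for all $g$ and for a countable dense set of $\zeta$.

By Fatou's lemma, for a.e. $t$,
$$\liminf_iE_i^{-2}\int_{Z_{2\rho}}(|y|^2+|H|^2)\,d\mu^i_t<\infty .$$
So Lemma 3.1 applies along a further subsequence depending on $t$, and produces a function $u(\cdot,t)$. This identifies the limits of the full sequences $G_i(t)$ as $Q\int\zeta u_l\,dx$ and $Q\int\zeta|u|^2dx$.

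The map $t\mapsto u(\cdot,t)\in L^2$ is weakly measurable, hence measurable. Fatou's lemma gives $\|u\|_{L^2(\hat D_{2\rho})}\le C$. By dominated convergence and density, for all $\zeta\in C_c(\hat D_{2\rho})$,
$$\iint\zeta\tilde y\to Q\int\zeta u\,dx\,dt,\qquad\iint\zeta|\tilde y|^2\to Q\int\zeta|u|^2dx\,dt .\tag{6.1}$$

**Step 2: the limit equation.** Let $\mathsf m_i$ be the $k\times k$ matrix with entries $\nabla y_l\cdot\mathsf M(T_i)\nabla y_{l'}$. These matrices are symmetric and uniformly positive, and they converge to a matrix $\mathsf m$. By (4.4),
$$((I-\Pi(S))v)_y=\mathsf m_iH_y+O(\tau|H|).$$
Test (5.1) with $\zeta\cdot y$, where $\zeta\in C_c^\infty(\hat D_{2\rho},\mathbb R^k)$. By Lemma 6.1,
$$\iint(\partial_t\zeta\cdot y+\mathsf m_i\zeta\cdot H_y)=O(E_i^2).$$
Applying (2.6) on each slice turns this into
$$\iint y\cdot\big(\partial_t\zeta+\mathcal L_i(\mathsf m_i\zeta)\big)=O(E_i^2).$$
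Divide by $E_i$ and use (6.1). We obtain $\partial_tu=\mathsf m\mathcal Lu$ in distributions.

**Step 3: improvement.** By Lemma 2.1(2), $\mathsf m^{-1/2}u$ solves a strongly parabolic system with constant coefficients. Hence $u$ is smooth, and $\ell(x)=u(0,0)+Du(0,0)x$ satisfies
$$|\ell(0)|+|D\ell|\le C,\qquad|u-\ell|\le C(|x|^2+|t|)\quad\text{on }\hat D_\rho .$$
The constant does not depend on the sequence.

Let $a_i'+T'_i=\{y=E_i\ell(x)\}$. Then $|a_i'-a_i|+|T_i'-T_i|\le C_1E_i$ for a fixed $C_1$. By (6.1) and Lemma 5.2(2), for small $\kappa$,
$$\limsup_i\frac{1}{E_i^2\kappa^{m+4}}\iint_{W_\kappa}\operatorname{dist}(z,a_i'+T_i')^2\le\frac Q{\kappa^{m+4}}\int_{\hat D_{C\kappa}}|u-\ell|^2dx\,dt\le C_2\kappa^2 .$$
Choose $\kappa$ with $C_2\kappa^2<\kappa^{3/2}$. By Lemma 5.2(3), the rescaled flows are standard for $T'_i$ for large $i$. This is a contradiction. ∎

## 7. Proof of Theorem A

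Put $\alpha=3/4$, $r_l=\kappa^l/16$ and $\Sigma'=\Sigma\cap(\overline B_{7/8}\times[-\frac34,\frac34])$. We decrease $\varepsilon$ finitely many times.

**Step 1: iteration.** Let $p=(z,t)\in\Sigma'$. By Lemma 5.2(3) and a contradiction argument, $\mu^{p,r_0}$ is standard for $T$ once $\varepsilon$ is small, uniformly in $p$. Its excess relative to $a_0+T_0:=(T-z)/r_0$ is at most $CE$.

Iterating Proposition 6.2 gives planes $a_l+T_l$. The flow $\mu^{p,r_l}$ is standard for $T_l$, its excess relative to $a_l+T_l$ is at most $CEr_l^\alpha$, and
$$|T_{l+1}-T_l|+|\kappa a_{l+1}-a_l|\le CEr_l^\alpha .$$
By (5.3), $a_l\to0$. Summing the increments of $T_l$ and of $r_la_l$, we find a plane $T_p$ with $|a_l|+|T_l-T_p|\le CEr_l^\alpha$. Using the mass bounds for standard flows, we get, for $r\le r_0$,
$$\operatorname{dist}(z,T)+|T_p-T|\le CE,\qquad\iint_{W_r(p)}\operatorname{dist}(\cdot,z+T_p)^2\le CE^2r^{m+4+2\alpha}.\tag{7.1}$$

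There is also a nondecreasing function $\omega$, independent of the flow and of $p$, with $\omega(0+)=0$ and
$$|\mu_s^{p,r}(\phi)-Q\mu_{T_p}(\phi)|\le\omega(Er^\alpha)\|\nabla\phi\|_\infty\tag{7.2}$$
for $r\le r_0/2$, $|s|\le1$ and $\phi\in C_c^1(B_1)$. This follows by contradiction from Lemma 5.2(2), applied at the scale $r_l$ with $r_{l+1}<2r\le r_l$.

**Step 2: comparing planes.** Let $p=(z,t)$ and $p'=(z',t')$ be distinct points of $\Sigma'$, and put $r=|z-z'|+|t-t'|^{1/2}$. We claim that
$$\operatorname{dist}(z,z'+T_{p'})+r|T_p-T_{p'}|\le CEr^{1+\alpha}.\tag{7.3}$$
For $r>r_0/2$ this follows from the first part of (7.1).

Otherwise, let $\pi$ be the orthogonal projection onto $z+T_p$. Affine maps on this plane form a finite-dimensional space. So for small $\varepsilon$, (7.2) implies that every affine map $\ell$ satisfies
$$\sup_{(z+T_p)\cap B_r(z)}|\ell|^2\le Cr^{-m-2}\iint_{W_r(p)}|\ell\circ\pi|^2 .$$
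Take $\ell=T_{p'}^\perp(\cdot-z')$. Then
$$|\ell\circ\pi|\le\operatorname{dist}(\cdot,z+T_p)+\operatorname{dist}(\cdot,z'+T_{p'}).$$
Since $W_r(p)\subset W_{2r}(p')$, estimate (7.1) at $p$ and $p'$ gives (7.3).

**Step 3: the support is a graph.** Use coordinates adapted to $T$. Each $T_p$ is the graph of a matrix $P_p$ with $|P_p|\le CE$. For small $\varepsilon$, (7.3) shows that $r$ is comparable to the parabolic distance $d=|x-x'|+|t-t'|^{1/2}$. Hence $\Sigma'$ is the graph of a function $u$ on a compact set $\Omega$ of points $(x,t)$. It satisfies $|u|\le CE$ and
$$|u(x',t')-u(x,t)-P_p(x'-x)|+d\,|P_{p'}-P_p|\le CEd^{1+\alpha}.\tag{7.4}$$

We claim that $\Omega$ contains $\Omega_0=D_{3/4}\times(-\frac23,\frac23)$. Suppose that $(x_*,t_*)\in\Omega_0$ has parabolic distance $d>0$ from $\Omega$, attained at the projection of $p\in\Sigma'$. By Lemma 5.2(2), $\Omega$ is nonempty and $d$ is small when $\varepsilon$ is small.

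The point $z_*$ of $z+T_p$ above $x_*$ lies in $B_{2d}(z)$. Apply (7.2) at scale $4d$ and time $t_*$. It gives a point of $\operatorname{spt}\mu_{t_*}$ within distance $o(1)\,d$ of $z_*$, where $o(1)\to0$ as $\varepsilon\to0$. This point belongs to $\Sigma'$, and its projection is closer than $d$ to $(x_*,t_*)$. That is a contradiction.

So, for every $|t|<2/3$, the measure $\mu_t$ in $B_{7/8}\cap\{|x|<3/4\}$ is carried by the $C^1$ graph $\Gamma_t$ of $u(\cdot,t)$, and $Du=P_p$. Letting $r\to0$ in (7.2) shows that $\mu_t$ has $m$-density $QF(T_p)$ at every point of this graph. Therefore $\mu_t=QF(S)\mathcal H^m\llcorner\Gamma_t$ there.

**Step 4: the equation.** Let $\psi\in C_c^\infty(\Omega_0,\mathbb R^k)$. For small $r$, use a partition of unity to write $\psi=\sum_j\psi_j$. We choose the supports to have parabolic diameter at most $r$ and bounded overlap, with
$$|\psi_j|+r|D\psi_j|+r^2|\partial_t\psi_j|\le C_\psi .$$
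Let $\ell_j(x)$ be the spatial affine Taylor polynomial of $u$ at a point of $\operatorname{spt}\psi_j$. Test (5.1) with
$$\phi_j=\frac{\psi_j\cdot(y-\ell_j(x))}{Qf(D\ell_j)},$$
multiplied by a vertical cutoff that equals $1$ near the graph.

By (7.4), $|\phi_j|\le Cr^{1+\alpha}$ on $\Sigma$. So the terms containing $\mathfrak D$ and $H\cdot v$ tend to zero as $r\to0$, even after summation over $j$. For the other terms we use $d\mu_t=Qf(Du)\,dx$. On the graph, (7.4) gives
$$Qf(Du)\,\partial_t\phi_j=\partial_t\psi_j\cdot(u-\ell_j)+O(r^{2\alpha-1}),$$
$$Qf(Du)\,\nabla\phi_j\cdot(I-\Pi)v=\psi_j\cdot(v_y-Du\,v_x)+O(r^\alpha|v|).$$
The second line uses that $w\mapsto w_y-Du\,w_x$ vanishes on $S$, the image of $\Pi(S)$.

We have $\int\partial_t\psi_j\cdot\ell_j\,dx\,dt=0$ and $2\alpha>1$. Summing over $j$ and letting $r\to0$ yields
$$\partial_tu=v_y-Du\,v_x\in L^2_{\rm loc}(\Omega_0).\tag{7.5}$$
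This says that the graphs move with velocity $v$, up to tangential terms.

**Step 5: smoothness.** Vertical variations give $\operatorname{div}Df(Du)=f(Du)H_y$ for a.e. $t$. On the ball $|P|\le CE$, the Hessian $D^2f$ is within $CE$ of $\mathcal A$. Difference quotients and Gårding's inequality therefore give $D^2u\in L^2_{\rm loc}(\Omega_0)$.

By Theorem C, $H_x=-Du^tH_y$. Thus (7.5) becomes
$$\partial_tu=\frac{\mathsf m(Du)}{f(Du)}\operatorname{div}Df(Du),\tag{7.6}$$
where $\mathsf m(P)_{ll'}=\nabla(y-Px)_l\cdot\mathsf M(\operatorname{graph}P)\,\nabla(y-Px)_{l'}$.

Regard (7.6) as a homogeneous linear system for $u$ in nondivergence form. By (7.4), its coefficients differ from those of $\mathsf m(0)\mathcal L$ by at most $CE$ in the parabolic $C^\alpha$ norm.

For a fixed cutoff $\eta$, the function $\eta u$ solves the same system with a source of $C^\alpha$ norm at most $CE$. The operator $\partial_t-\mathsf m(0)\mathcal L$ has maximal regularity in both $L^2$ and parabolic $C^\alpha$ [LSU, Chapter VII]. For small $\varepsilon$, the Neumann series for the perturbed system converges in both spaces. Hence $\eta u\in C^{2+\alpha,1+\alpha/2}$, with norm at most $CE$. Differentiating (7.6) and applying interior Schauder estimates gives smoothness and the bounds $\|u\|_{C^l}\le C_lE$ on $D_{2/3}\times(-\frac12,\frac12)$. ∎

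## 8. Proof of Theorem B

Let $\mathfrak S=\mathfrak D+|H|^2\mu_t\,dt$. For $0\le\phi\in C_c^1(U)$, inequality (1.1) shows that $t\mapsto\mu_t(\phi)$ is a nonincreasing function plus a locally absolutely continuous one. Its distributional derivative is given by (5.1). So, for all $t_1,t_2$ in an open interval $J'\Subset J$,
$$|\mu_{t_2}(\phi)-\mu_{t_1}(\phi)|\le C\int_{U\times J'}\phi\,d\mathfrak S+C\iint_{U\times J'}|\nabla\phi||H| .\tag{8.1}$$

For a.e. $t_0$, the slice at $t_0$ is integral and $\mathfrak S(U\times\{t_0\})=0$. Fix such a time. For $\mathcal H^m$-a.e. $z\in U$, the point $p=(z,t_0)$ has two properties:

- $\mu_0^{p,r}\rightharpoonup q\mu_T$ as $r\to0$ for some $T$, where $q\ge0$ is the multiplicity at $z$ (zero off $M$).
- $\epsilon(r):=r^{-m}\mathfrak S(W_r(p))\to0$.

The first is standard for rectifiable measures. For the second, consider the points of a compact set $K$ at which $\limsup\epsilon(r)>s>0$. By the Vitali covering lemma, their $\mathcal H^m_{10\delta}$ measure is at most
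$$Cs^{-1}\,\mathfrak S\big(B_\delta(K)\times(t_0-\delta^2,t_0+\delta^2)\big),$$
which tends to zero with $\delta$.

Fix such a point $p$, and put $b(r)=r^{-m}\sup_{|t-t_0|<r^2}\mu_t(B_r(z))$. By (8.1) and Cauchy–Schwarz, for small $r$,
$$b(r)\le C_p+C\sqrt{\epsilon(2r)\,b(2r)}\le C'_p+\tfrac12b(2r).$$
Hence $b$ is bounded as $r\to0$. Applying (8.1) again shows that $\mu_s^{p,r}\rightharpoonup q\mu_T$ uniformly for bounded $s$.

If $q=0$, Lemma 5.1 shows that $p\notin\Sigma$. If $q\ge1$ and $\theta\ge q$ almost everywhere in a space-time neighbourhood of $p$, then Theorem A applies to $\mu^{p,r}$ for small $r$, with $Q=q$. So $p$ is regular. The condition on $\theta$ is automatic for $q=1$, which proves part (2).

For part (1), let $O$ be an open set meeting $\Sigma$. By Lemma 5.1, $O$ has positive $\mu_t\,dt$ measure. Let $Q$ be the least multiplicity that occurs in $O$ on a set of positive measure. By Fubini's theorem, $O$ contains a point $p$ as above with $q=Q$, and this point is regular. ∎
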